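\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\SA}{\mathcal{A}}
\newcommand{\SC}{\mathcal{C}}
\newcommand{\SD}{\mathcal{D}}
\newcommand{\SE}{\mathcal{E}}
\newcommand{\SF}{\mathcal{F}}
\newcommand{\SG}{\mathcal{G}}
\newcommand{\SP}{\mathcal{P}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Diff}{\operatorname{Diff}}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

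\title{Algebraic K--theory and Exotic Families of Contactomorphisms of Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in a stable range, the homotopy groups of the smooth Whitehead spectrum of a point inject into those of the contactomorphism group of the standard sphere, as a direct summand from degree two on. It follows that every standard contact sphere of large dimension has formally trivial, non--contractible families of contactomorphisms in infinitely many degrees. The argument uses the action functional to show that compactly supported symplectomorphisms of Euclidean space are stably trivial as pseudoisotopies.
\end{abstract}
\maketitle

\noindent Let $\Cont(\S^{2n+1},\xi_0)$ be the group of coorientation preserving contactomorphisms of the standard sphere. Casals and Presas \cite{CP} showed that the Reeb flow has infinite order in its fundamental group for $n\neq3$. Casals and Sp\'a\v{c}il \cite{CS} then showed that the inclusion of $U(n+1)$ is injective on all homotopy groups, for every $n$. For $n=1$ there are no other classes \cite{El,EM}. We prove that in high dimensions the group also contains the algebraic $K$--theory of spaces. Denote by $\Wh$ the smooth Whitehead spectrum of a point, the complement of the sphere spectrum in Waldhausen's $A(*)$.

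\begin{theorem}\label{thm:split}
Let $k\geq1$ and $n\geq3k+8$. There is an injective homomorphism
$$\pi_k(U(n+1))\oplus\pi_{k+2}(\Wh)\longrightarrow\pi_k(\Cont(\S^{2n+1},\xi_0)).$$
For $k\geq2$ its image is a direct summand.
\end{theorem}

\noindent For instance $\pi_3(\Wh)=\Z/2$, so for $n\geq11$ the fundamental group is not generated by the Reeb flow. See \cite{Ro1,Ro2} for further homotopy groups of $\Wh$.\\

\noindent The unitary classes are detected by the derivative at a point. The classes of infinite order in $\pi_*(\Wh)$ are detected in the diffeomorphism group. This leaves the basic question of whether the standard sphere has any family of contactomorphisms that is non--trivial for a reason beyond differential topology. A class is \emph{formally trivial} if it can be contracted through diffeomorphisms in such a way that the resulting sphere of contact structures contracts through almost contact structures. The following result shows that such families exist.

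\begin{theorem}\label{thm:formal}
In Theorem \ref{thm:split}, every element of $\pi_{k+2}(\Wh)$ that has odd order and is fixed by the duality involution gives a formally trivial class.
\end{theorem}

\noindent Every irregular prime provides such elements. The group $K_{22}(\Z)=\Z/691$ yields the following

\begin{corollary}\label{cor:691}
Let $n\geq71$. For every $j\geq0$ the group $\pi_{20+1380j}(\Cont(\S^{2n+1},\xi_0))$ contains a formally trivial element of order $691$.
\end{corollary}

\noindent The source of rigidity is the next statement, valid in all dimensions and degrees. A compactly supported diffeomorphism of $\R^{2N}$ is in particular a pseudoisotopy of $\R^{2N-1}$, and so it defines a point of the stable pseudoisotopy space $\SP\simeq\Omega^{\infty+2}\Wh$.

\begin{theorem}\label{thm:symp}
The map $\Symp_c(\R^{2N})\longrightarrow\SP$ is null--homotopic.
\end{theorem}

\noindent Pseudoisotopy theory was brought into symplectic topology by Eliashberg and Gromov \cite{EG}, who used functions without critical points to detect families of Lagrangians. We use their point of view, together with a finite--dimensional approximation of the action functional in the tradition of Conley and Zehnder \cite{CZ}. Related torsion invariants of Lagrangians and Legendrians are studied in \cite{CoP,AIS}. Symplectic pseudoisotopies and their components are treated in \cite[Chapter 14]{CE}, and symplectic Gromoll maps in \cite{CKS}. Eliashberg and Kragh have announced in lectures that Waldhausen's $h$--cobordism space gives non--trivial families of Legendrian unknots, and non--trivial homotopy in the contactomorphism group, for spheres of large dimension. That announcement precedes this note and may overlap with it. We know of no written account and do not use it. We do not determine the complementary summand in Theorem \ref{thm:split}, and we obtain nothing in degree zero.\\

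\noindent Section \ref{sec:pre} collects the results that we quote. Theorem \ref{thm:symp} is proved in Section \ref{sec:symp}, Theorem \ref{thm:split} in Section \ref{sec:spheres} and Theorem \ref{thm:formal} in Section \ref{sec:formal}. Section \ref{sec:higher} leaves the stable range and deduces Corollary \ref{cor:691}.

\section{Preliminaries}\label{sec:pre}

\noindent A \emph{family} in a space of smooth maps has a compact parameter space and is continuous in the $C^\infty_{loc}$--topology. We also require that the compact sets and constants in the definition of the space can be chosen uniformly in the parameter. Homotopies, fibrations and weak equivalences refer to such families. The subscript $c$ indicates compact support.

\subsection{Contactomorphism groups}
The complement of a point in $(\S^{2n+1},\xi_0)$ is the standard contact $\R^{2n+1}$, see \cite[Proposition 2.1.8]{Ge}. Thus $\Cont_c(\R^{2n+1})$ is a subgroup of $\Cont(\S^{2n+1},\xi_0)$.

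\begin{lemma}\label{lem:frames}
Composition $U(n+1)\times\Cont_c(\R^{2n+1})\longrightarrow\Cont(\S^{2n+1},\xi_0)$ is a weak equivalence.
\end{lemma}
\begin{proof}
Evaluation of the derivative at a point fibres $\Cont(\S^{2n+1},\xi_0)$ over the bundle of conformally symplectic frames of $\xi_0$. Its restriction to $U(n+1)$ is a weak equivalence \cite[Section 3]{CS}. The fibre consists of the contactomorphisms that fix the point and the contact hyperplane there pointwise. Conjugation by the dilations $(x,y,z)\mapsto(tx,ty,t^2z)$ of a Darboux chart contracts the germs of these maps to the identity, as in \cite[Theorem 2.6.7]{Ge}. By isotopy extension the fibre is equivalent to the group of contactomorphisms that are the identity near the point.
\end{proof}

\noindent An almost contact structure is a cooriented hyperplane field with a conformal class of symplectic forms on it. For a closed contact manifold $(M,\xi)$, let $\SC(M,\xi)$ be the space of contact structures isotopic to $\xi$ and $\SA(M)$ the space of almost contact structures. Gray stability gives an exact sequence
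$$\pi_{k+1}(\SC(M,\xi))\stackrel{\delta}{\longrightarrow}\pi_k(\Cont(M,\xi))\longrightarrow\pi_k(\Diff(M)).$$

\begin{definition}
A class in $\pi_k(\Cont(M,\xi))$ is formally trivial if it is the image under $\delta$ of a class that vanishes in $\pi_{k+1}(\SA(M))$.
\end{definition}

\subsection{Pseudoisotopies}
Write $x=(x_0,x')\in\R\times\R^d$. Let $P(d)$ be the group of diffeomorphisms $\varphi$ of $\R\times\R^d$ that are the identity for $x_0\ll0$ and for $|x'|\gg0$, and have the form $\id\times\partial\varphi$ for $x_0\gg0$. This is the pseudoisotopy group of the $d$--disk. There is a fibration
$$\Diff_c(\R^{d+1})\stackrel{\kappa}{\longrightarrow}P(d)\stackrel{\partial}{\longrightarrow}\Diff_c(\R^d).$$

\noindent A \emph{model function} on a Euclidean space $V\oplus W$ of dimension $d+1$ is a sum $F_0=\ell\oplus Q$. Here $\ell$ is a linear function of norm one on $V$, and $Q$ is a non--degenerate quadratic form on $W$. In particular $|\nabla F_0|\geq1$. Let $\SE_c(F_0)$ be the space of functions without critical points that equal $F_0$ outside a compact set.\\

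\noindent There are global coordinates in which $F_0=x_0$. They are unique up to isotopy and a reflection of $x'$. In such coordinates
\begin{equation}\label{eq:cerf}
P(d)\longrightarrow\SE_c(F_0),\qquad\varphi\longmapsto x_0\circ\varphi,
\end{equation}
is a weak equivalence \cite{Ce}. It is convenient to relax the condition at infinity.

\begin{definition}
The space $\SE(F_0)$ consists of the functions $F$ without critical points such that $F-F_0$ is bounded and $|\nabla(F-F_0)|\leq\frac12|\nabla F_0|$ outside a compact set.
\end{definition}

\begin{lemma}\label{lem:tame}
The inclusion $\SE_c(F_0)\subset\SE(F_0)$ is a weak equivalence.
\end{lemma}
\begin{proof}
Let $\chi$ be a compactly supported function with values in $[0,1]$, equal to $1$ on the unit ball, and set $\chi_R(z)=\chi(z/R)$. Given a family of functions $F$, consider
$$F_0+(1-u+u\chi_R)(F-F_0),\qquad u\in[0,1].$$
This function equals $F$ on the ball of radius $R$. For $R$ large, outside that ball its gradient differs from $\nabla F_0$ by at most $\frac12|\nabla F_0|+O(1/R)<|\nabla F_0|$. Hence it has no critical points. The homotopy stays in $\SE(F_0)$, preserves $\SE_c(F_0)$ and ends in it.
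\end{proof}

\subsection{The Whitehead spectrum}
Adding a non--degenerate quadratic form in new variables defines a map $\SE(F_0)\longrightarrow\SE(F_0\oplus Q')$. Under the equivalences above, adding one positive square is the suspension $\sigma:P(d)\longrightarrow P(d+1)$, see \cite{Ig,EG}. Let $\SP$ be the homotopy colimit of the suspensions and $\st:P(d)\longrightarrow\SP$ the natural map. The following statement combines Igusa's stability theorem \cite{Ig} with the stable parametrized $h$--cobordism theorem \cite{WJR}.

\begin{theorem}\label{thm:stable}
There is a weak equivalence $\SP\simeq\Omega^{\infty+2}\Wh$. For $k\geq1$ and $d\geq3k+8$, the map $\st$ induces an isomorphism $\pi_k(P(d))\cong\pi_{k+2}(\Wh)$.
\end{theorem}

\noindent Adding a negative square is conjugate, by $F\mapsto-F$, to adding a positive one. Hence it is an isomorphism on homotopy groups in the same range. Since the two operations commute, $\SP$ is also the colimit of the spaces $\SE(F_0\oplus Q_M)$ for any increasing sequence of non--degenerate forms $Q_M$ with unbounded positive index.\\

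\noindent Spanier--Whitehead duality induces an involution $x\mapsto\bar x$ of $\pi_*(\Wh)$. The linearization map $A(*)\longrightarrow K(\Z)$ intertwines duality with the usual involution of $K(\Z)$. It is a rational equivalence \cite{Wa}. We need the following known fact.

\begin{lemma}\label{lem:dual}
Let $d\geq3k+8$ be odd. If $x\in\pi_k(P(d))\cong\pi_{k+2}(\Wh)$ has odd order and $\bar x=x$, then $x$ lies in the image of
$$\kappa\circ\partial:\pi_k(P(d+1))\longrightarrow\pi_k(\Diff_c(\R^{d+1}))\longrightarrow\pi_k(P(d)).$$
\end{lemma}
\begin{proof}
On homotopy groups $\kappa\circ\partial\circ\sigma=1+\iota$, where $\iota$ is the canonical involution of pseudoisotopies \cite{Ha}. Away from $2$ we have $\iota x=\varepsilon\bar x$, with a sign $\varepsilon$ that depends only on the parity of $d$, see \cite{Vo,ME}. For large odd $d$ the group $\pi_3(\Diff_c(\R^{d+1}))$ is torsion \cite{FH}, whereas duality acts by $-1$ on $\pi_5(\Wh)\otimes\Q\cong K_5(\Z)\otimes\Q\cong\Q$. Therefore $\varepsilon=1$ for $d$ odd, and the image contains $2x$. Since $x$ has odd order, it contains $x$.
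\end{proof}

\section{Symplectomorphisms of $\R^{2N}$}\label{sec:symp}

\noindent We now prove Theorem \ref{thm:symp}. Identify $\R^{2N}=\C^N$, and write the Hamiltonian vector field of a function $h$ as $i\nabla h$. Let $\ell$ be a linear function of norm one. Its flow $R_t$ is the translation by $ti\nabla\ell$. Given $\phi\in\Symp_c(\R^{2N})$, set
$$h=\ell\circ\phi,\qquad g=h-\ell,\qquad T=1+2\sup_z|\phi(z)-z|.$$
The function $g$ has compact support, and the flow of $h$ is $\phi^{-1}R_t\phi$. By (\ref{eq:cerf}), we must show that the map $\phi\mapsto h\in\SE_c(\ell)$ becomes null--homotopic after adding quadratic forms.

\subsection{A path of maps without fixed points}
Let $\Gamma_\phi$ be the path in the $(t,a)$--plane that goes straight from $(0,1)$ to $(T,1)$, and then straight to $(T,0)$.

\begin{lemma}\label{lem:nofix}
If $(t,a)\in\Gamma_\phi$ and $t>0$, then $R_{(1-a)t}\,\phi^{-1}R_{at}\,\phi$ has no fixed points.
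\end{lemma}
\begin{proof}
For $a=1$ the map is conjugate to a non--zero translation. For $t=T$ it moves every point by at least $T-2\sup|\phi(z)-z|=1$.
\end{proof}

\subsection{The action functional}
Let $W_M$ be the space of loops
$$\gamma(\theta)=\sum_{0<|m|\leq M}\gamma_me^{2\pi im\theta},\qquad\gamma_m\in\C^N,\quad\theta\in\R/\Z,$$
with the real $L^2$--inner product. The quadratic form
$$Q_M(\gamma)=\frac12\int_0^1\langle i\dot\gamma,\gamma\rangle\,d\theta=-\pi\sum_m m|\gamma_m|^2$$
is non--degenerate, with gradient $i\dot\gamma$. We realize $\SP$ as the colimit of the spaces $\SE(\ell\oplus Q_M)$.\\

\noindent Fix a continuous function $\rho:\R\longrightarrow[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $\nu\geq0$, let $S_\nu$ be the operator on $L^2(\R/\Z,\C^N)$ that kills the constants and multiplies the $m$--th Fourier mode by $\rho(|m|-\nu)$ for $m\neq0$. It is self--adjoint, has norm at most one, and commutes with $i$ and with differentiation. As $\nu\to\infty$, it converges strongly to the projection onto the functions of mean zero.\\

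\noindent For $t\geq0$, $a\in[0,1]$ and $M\geq\nu+1$ define a function on $\C^N\oplus W_M$ by
\begin{equation}\label{eq:action}
F_{t,a,\nu}(z,\gamma)=\ell(z)+Q_M(\gamma)+\int_0^a g\big(z+\sqrt t\,(S_\nu\gamma)(\theta)\big)\,d\theta.
\end{equation}
It depends continuously on $(\phi,t,a,\nu)$. Increasing $M$ only adds a quadratic form in the new variables. At the two ends of $\Gamma_\phi$ we have
\begin{equation}\label{eq:ends}
F_{0,1,\nu}=h\oplus Q_M,\qquad F_{T,0,\nu}=\ell\oplus Q_M.
\end{equation}
The integral in (\ref{eq:action}) is bounded and has bounded gradient. It vanishes when $\gamma$ is bounded and $z$ is large. On the other hand $|\nabla(\ell\oplus Q_M)|\to\infty$ as $\gamma\to\infty$. Hence $F_{t,a,\nu}$ belongs to $\SE(\ell\oplus Q_M)$ whenever it has no critical points.

\begin{proposition}\label{prop:nocrit}
Let $\{\phi_b\}_{b\in B}$ be a family in $\Symp_c(\R^{2N})$. Consider the pairs $(b,\nu)$ for which $F_{t,a,\nu}$ has a critical point for some $(t,a)\in\Gamma_{\phi_b}$. They form a compact subset of $B\times[0,\infty)$.
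\end{proposition}
\begin{proof}
Given $(z,\gamma)$, define loops
$$u=z+\sqrt t\,S_\nu\gamma,\qquad w(\theta)=\begin{cases}\nabla h(u(\theta)),&0\leq\theta<a,\\ \nabla\ell,&a\leq\theta<1.\end{cases}$$
The point $(z,\gamma)$ is critical if and only if $\int_0^1w\,d\theta=0$ and $i\dot\gamma+\sqrt t\,S_\nu w=0$. These equations imply
\begin{equation}\label{eq:crit}
\int_0^1w\,d\theta=0,\qquad\dot u=t\,i\,S_\nu^2w.
\end{equation}
The functions $w$ and the numbers $t$ are uniformly bounded, so $\dot\gamma$ and $\dot u$ are uniformly bounded in $L^2$. The loop $u$ meets the support of $g$, for otherwise $w=\nabla\ell$ would have non--zero mean. Thus $u$ and $\gamma$ are uniformly bounded in the Sobolev space $H^1$, and $z$, the mean of $u$, is uniformly bounded. In particular the critical points with bounded $\nu$ lie in a compact set, and the set of pairs in the statement is closed.\\

\noindent Suppose that there is a sequence of critical points with $\nu\to\infty$. Pass to a subsequence along which $b$, $t$ and $a$ converge and the loops $u$ converge uniformly. Then the functions $w$ converge in $L^2$ to the function $w$ associated to the limit, which has mean zero. Hence $S_\nu^2w$ has the same limit, and (\ref{eq:crit}) gives
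$$\int_0^1w\,d\theta=0,\qquad\dot u=t\,i\,w,\qquad(t,a)\in\Gamma_\phi,$$
for the limiting data. If $t=0$, then $a=1$, the loop $u$ is constant and $\nabla h(u)=0$. This is impossible because $h$ is a submersion. If $t>0$, the closed loop $u$ follows the flow of $h$ for time $at$ and then the flow of $\ell$ for time $(1-a)t$. So $u(0)$ is a fixed point of the map in Lemma \ref{lem:nofix}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:symp}]
Let $B\longrightarrow\Symp_c(\R^{2N})$ be a CW approximation, so that each closed cell is a family. Apply Proposition \ref{prop:nocrit} to each cell. By induction on the skeleta, there is a continuous function $\nu:B\longrightarrow[0,\infty)$ such that $F_{t,a,\nu'}$ has no critical points for $(t,a)\in\Gamma_{\phi_b}$ and $\nu'\geq\nu(b)$. Indeed, by compactness a function with this property on the boundary of a cell keeps it on a collar, and further inside it can be raised to a large constant.\\

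\noindent As $(t,a)$ runs along $\Gamma_{\phi_b}$, the functions $F_{t,a,\nu(b)}$ define a homotopy of maps $B\longrightarrow\SP$. By (\ref{eq:ends}) it joins the given map to the constant one. It is constant where $\phi_b=\id$.
\end{proof}

\section{Contactomorphisms of Spheres}\label{sec:spheres}

\noindent Set $N=n+1$. We construct a homomorphism $L:P(n)\longrightarrow\Cont_c(\R^{2n+1})$ by cotangent lifts. We then use Theorem \ref{thm:symp} to recover the stable class of a pseudoisotopy from its image.

\subsection{A Liouville structure}
Let $(x,p)$ be the coordinates of $T^*\R^N=\R^{2N}$, with $x=(x_0,x')$, $p=(p_0,p')$ and $\omega=dp\wedge dx$. Choose a compactly supported function $\mu:\R\longrightarrow[0,1]$ with $\mu=1$ on $[-1,1]$ and $|\mu'|\leq1/4$. Define
$$\beta(x)=1-\mu(x_0)\mu(|x'|),\qquad\lambda=p\,dx-d(\beta p_0),\qquad H=x_0+|p|^2.$$
The Liouville vector field of $\lambda$ is
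$$Z=p\cdot\partial_p+\beta\,\partial_{x_0}-p_0\nabla\beta\cdot\partial_p.$$
It grows linearly, so it is complete. Since $|\nabla\beta|\leq1/2$, we have $ZH\geq\beta+|p|^2$. Fix $c$ so large that $ZH\geq1$ on $\{H\geq c-1\}$. Let $\Sigma=\{H=c\}$, with contact form $\alpha=\lambda|_\Sigma$ and contact structure $\xi=\ker\alpha$. The flow of $Z$ identifies $(\{H\geq c\},\lambda)$ with the half--symplectization $([0,\infty)\times\Sigma,e^s\alpha)$.

\begin{lemma}
The contact manifold $(\Sigma,\xi)$ is the standard $\R^{2n+1}$.
\end{lemma}
\begin{proof}
Deform $\beta$ linearly to the constant $1$. The Liouville fields remain transverse to $\Sigma$, and $\alpha$ changes only on a compact set. By Gray stability we may assume $\beta=1$. Then each trajectory $(x_0+s,x',e^sp)$ crosses both $\Sigma$ and $\{x_0=0\}$ exactly once. On the latter $\lambda=p'dx'-dp_0$.
\end{proof}

\noindent Interpolate between $Z$ on $\{H\geq c\}$ and $\partial_{x_0}$ on $\{H\leq c-1\}$. This gives a complete vector field along which $H$ has derivative at least $1$. Projecting to $\Sigma$ along its trajectories, we obtain global coordinates
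$$(r,y):\R^{2N}\stackrel{\cong}{\longrightarrow}\R\times\Sigma,\qquad r=H.$$
For $r\geq c$, the field $Z$ is a positive multiple of $\partial_r$. We use these coordinates to regard $P(2n+1)$ as a group of diffeomorphisms of $\R^{2N}$.

\begin{definition}
Let $\SD$ be the group of diffeomorphisms of $\R\times\Sigma$ that are the identity for $r\ll0$ and for $y$ outside a compact set, and have the form $(r,y)\mapsto(f(r,y),\psi(y))$ for $r\gg0$. Let $\SG\subset\SD$ be the subgroup preserving $\omega$.

Let $\SF$ be the space of functions $F$ without critical points that equal $r$ for $r\ll0$ and for $y$ outside a compact set, and satisfy $\partial_rF>0$ for $r\gg0$. Define $e:\SD\longrightarrow\SF$ by $e(\Psi)=H\circ\Psi$.
\end{definition}

\begin{lemma}\label{lem:equiv}
The inclusions $\SE_c(H)\subset\SF$ and $P(2n+1)\subset\SD$, and the map $e$, are weak equivalences.
\end{lemma}
\begin{proof}
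Let $\{F_b\}$ be a family in $\SF$, with $\partial_rF_b>0$ for $r\geq r_0$. There is a family $F'_b$ that equals $F_b$ near $\{r\leq r_0\}$, satisfies $\partial_rF'_b>0$ for $r\geq r_0$, and equals $r$ outside a compact set. Indeed, such functions exist locally in $(b,y)$, and they can be patched with a partition of unity in $(b,y)$. The linear homotopy from $F_b$ to $F'_b$ stays in $\SF$, and it stays in $\SE_c(H)$ when $F_b$ belongs to it. This proves the first claim. The second follows by applying the same homotopy to the component $f$ of an element of $\SD$. Finally, the restriction of $e$ to $P(2n+1)$ is the map (\ref{eq:cerf}).
\end{proof}

\noindent Let $\Psi\in\SG$. For $r\gg0$ the form $\Psi^*\lambda$ is a positive multiple of $\psi^*\alpha$, and its differential is $d(e^s\alpha)$. Contracting with $\partial_s$ shows that $\psi$ is a contactomorphism. Then $\Psi^*\lambda-\lambda$ is a closed multiple of $\alpha$, so it vanishes. Thus $\Psi$ agrees for $r\gg0$ with the lift of $\psi$ to the symplectization. We obtain a sequence
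\begin{equation}\label{eq:fib}
\Symp_c(\R^{2N})\longrightarrow\SG\longrightarrow\Cont_c(\Sigma),\qquad\Psi\longmapsto\psi.
\end{equation}
It is a Serre fibration: a family of contact isotopies lifts to $\SG$ by cutting off the homogeneous Hamiltonians near $s=0$.

\subsection{Cotangent lifts}
By rescaling, we may replace $P(n)$ with the weakly equivalent subgroup of those $\varphi$ that are supported in $\{x_0\geq-1,\ |x'|\leq1\}$ and have the form $\id\times\partial\varphi$ for $x_0\geq1$. Consider the cotangent lift
$$\widehat\varphi(x,p)=\big(\varphi(x),(D\varphi(x))^{-T}p\big).$$
The function $\beta$ vanishes on the box $\{|x_0|\leq1,\ |x'|\leq1\}$, and it depends only on $x_0$ when $|x'|\leq1$. Hence $\varphi$ preserves the vector field $\beta\,\partial_{x_0}$. It follows that $\widehat\varphi$ preserves $\beta p_0$, and therefore $\lambda$ and $Z$.\\

\noindent The lift $\widehat\varphi$ is supported in $Y=\{x_0\geq-1,\ |x'|\leq1\}\subset\R^{2N}$. This set is invariant under the flow of $Z$, and $H|_Y$ is proper and bounded below. So $Y$ projects to a compact subset of $\Sigma$, and $\widehat\varphi$ permutes the trajectories of $Z$ along which $H\to\infty$. Hence $\widehat\varphi\in\SG$. Define
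$$L:P(n)\longrightarrow\Cont_c(\Sigma)$$
by sending $\varphi$ to the image of $\widehat\varphi$ in (\ref{eq:fib}).

\begin{proposition}\label{prop:susp}
Under the equivalences of Lemma \ref{lem:equiv}, the map $P(n)\longrightarrow\SD$, $\varphi\mapsto\widehat\varphi$, induces the iterated suspension $\sigma^{n+1}:\pi_k(P(n))\longrightarrow\pi_k(P(2n+1))$.
\end{proposition}
\begin{proof}
Set $f=x_0\circ\varphi$. Then $e(\widehat\varphi)=f(x)+|(D\varphi)^{-T}p|^2$. Deform this function linearly to $f(x)+|p|^2$. Each intermediate function is the sum of $f$ and a fibrewise positive definite quadratic form. A critical point would satisfy $p=0$ and $df=0$, so there is none. These functions equal $H$ outside $Y$. Since $f-x_0$ is supported where $\beta=0$, we have $Z(f+|p|^2)=ZH$. Also $Z(e(\widehat\varphi))=(ZH)\circ\widehat\varphi$. Both are positive for $r\gg0$, so the deformation lies in $\SF$.\\

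\noindent The function $f\oplus|p|^2\in\SE(H)$ is the $(n+1)$--fold suspension of $f$. It is moved into $\SE_c(H)$ by the homotopy
$$H+\big(1-u+u\chi_R(p)\big)(f-x_0),\qquad u\in[0,1],$$
for $R$ large, as in Lemma \ref{lem:tame}. The derivative of this function along $Z$ equals $ZH$ outside a compact set. So this homotopy also lies in $\SF$.
\end{proof}

\subsection{The splitting}
\begin{proposition}\label{prop:retract}
For all $n,k\geq1$ there is a pointed map $q:\pi_k(\Cont_c(\Sigma))\longrightarrow\pi_k(\SP)$ such that $q\circ L_*=\st_*$. It is a homomorphism for $k\geq2$.
\end{proposition}
\begin{proof}
Choose a CW pair $(G,B)$ approximating $(\SG,\Symp_c(\R^{2N}))$. The map $e$ sends $B$ into $\SE_c(H)$. By Lemma \ref{lem:equiv} it is homotopic relative to $B$ to a map $G\longrightarrow\SE_c(H)$. Stabilizing, we obtain $E:G\longrightarrow\SP$.\\

\noindent The polynomial symplectomorphism
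$$\Theta(x,p)=(x_0+|p|^2,\ x'+2p_0p',\ p)$$
satisfies $x_0\circ\Theta=H$. Hence $\Theta$ identifies $\SE_c(H)$ with $\SE_c(x_0)$, and it identifies $H\circ\phi$ with $x_0\circ(\Theta\phi\Theta^{-1})$. By Theorem \ref{thm:symp}, the restriction $E|_B$ is null--homotopic. Thus $E$ extends to the mapping cone $G\cup CB$. Using the fibration (\ref{eq:fib}), define $q$ as the composition
$$\pi_k(\Cont_c(\Sigma))\cong\pi_k(G,B)\longrightarrow\pi_k(G\cup CB)\longrightarrow\pi_k(\SP).$$
It is a homomorphism for $k\geq2$. On classes that come from $\pi_k(G)$ it agrees with $E_*$. Proposition \ref{prop:susp} then gives $q\circ L_*=\st_*\circ\sigma^{n+1}=\st_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
For $n\geq3k+8$, the map $\st_*:\pi_k(P(n))\longrightarrow\pi_k(\SP)\cong\pi_{k+2}(\Wh)$ is an isomorphism by Theorem \ref{thm:stable}. By Proposition \ref{prop:retract}, the homomorphism $L_*$ is injective, and it is split injective for $k\geq2$. Lemma \ref{lem:frames} concludes the proof.
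\end{proof}

\section{Formally Trivial Classes}\label{sec:formal}

\noindent The first step is a known statement about pseudoisotopies, compare \cite{GKK}. We include a proof by Hopf's secant argument.

\begin{lemma}\label{lem:secant}
Let $\{\varphi_b\}$ be a based family in $P(d)$. The derivatives $D(\partial\varphi_b):\R^d\longrightarrow GL(d,\R)$ form a based null--homotopic family of maps equal to the identity matrix outside a compact set.
\end{lemma}
\begin{proof}
Let $v_0$ be the unit vector in the $x_0$--direction. The secants
$$v_\tau(x)=\frac{\varphi(x+\tau v_0)-\varphi(x)}{\tau},\qquad\tau>0,$$
are nowhere zero. They equal $v_0$ outside a compact set, uniformly for bounded $\tau$. As $\tau\to0$ they converge to the first column of $D\varphi$. Since $x_0\circ\varphi-x_0$ is bounded, $v_\tau$ has positive first coordinate for $\tau$ large, and it can then be deformed linearly to $v_0$.\\

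\noindent Lift this homotopy through the fibration $GL(d+1,\R)\longrightarrow\R^{d+1}\setminus\{0\}$ given by the first column. This deforms $D\varphi$, with compact support, to a block triangular matrix. Its lower $d\times d$ block is the identity for $x_0\ll0$ and $D(\partial\varphi)$ for $x_0\gg0$. As $x_0$ varies, this block is the required homotopy.
\end{proof}

\begin{proposition}\label{prop:formal}
Let $k\geq1$ and $x\in\pi_k(P(n))$. Suppose that $\sigma^{n+1}x$ lies in the image of $\kappa\circ\partial:\pi_k(P(2n+2))\longrightarrow\pi_k(P(2n+1))$. Then $L_*x$ is formally trivial in $\pi_k(\Cont(\S^{2n+1},\xi_0))$.
\end{proposition}
\begin{proof}
Represent $x$ by $\{\varphi_b\}_{b\in\S^k}$. By Proposition \ref{prop:susp} there is a based homotopy $\Psi_{b,u}\in\SD$, $u\in[0,1]$, with
$$\Psi_{b,0}=\phi_b\in\Diff_c(\R\times\Sigma),\qquad\Psi_{b,1}=\widehat\varphi_b,$$
where the family $\phi_b$ lies in the image of $\partial$. Let $\psi_{b,u}\in\Diff_c(\Sigma)$ be the diffeomorphism induced by $\Psi_{b,u}$ for $r\gg0$. Then $\psi_{b,0}=\id$ and $\psi_{b,1}=L(\varphi_b)$. The contact structures $\xi_{b,u}=\psi_{b,u}^*\xi$ equal $\xi$ for $u=0,1$ and when $b$ is the base point. They form a $(k+1)$--sphere whose image under $\delta$ is $\pm L_*x$. It suffices to contract this sphere through almost contact structures equal to $\xi$ outside a compact set.\\

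\noindent Set $\omega_{b,u}=\Psi_{b,u}^*\omega$, so that $\omega_{b,1}=\omega$. By Lemma \ref{lem:secant}, the family $\omega_{b,0}=\phi_b^*\omega$ contracts to $\omega$ through non--degenerate $2$--forms equal to $\omega$ outside a compact set. To see this, deform $D\phi_b$ to the identity matrix, and deform $\phi_b$ linearly to the identity map. Use this contraction to define $\omega_{b,u}$ for $u\in[-1,0]$, with $\omega_{b,-1}=\omega$. Put $\xi_{b,u}=\xi$ for these values of $u$.\\

\noindent A non--degenerate $2$--form on $\R\times\Sigma$ induces an almost contact structure on each slice $\{r\}\times\Sigma$. The hyperplane is the kernel of its contraction with $\partial_r$, and the conformal symplectic structure is its restriction. Let $\eta_{b,u,r}$ and $\eta_r$ be the structures induced by $\omega_{b,u}$ and $\omega$. Then:
\begin{itemize}
\item[-] $\eta_r=\xi$ for $r\geq c$, and $\eta_{b,u,r}=\xi_{b,u}$ for $r\gg0$;
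\item[-] $\eta_{b,u,r}=\eta_r$ for $r\ll0$, for $u=\pm1$, when $b$ is the base point, and outside a fixed compact subset of $\Sigma$.
\end{itemize}
Choose a path of automorphisms $A_r$ of the bundle $T\Sigma$, with $A_r=\id$ for $r\geq c$ and $A_r\eta_r=\xi$ for all $r$. As $r$ decreases, the structures $A_r\eta_{b,u,r}$ give the required contraction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formal}]
Let $x\in\pi_k(P(n))\cong\pi_{k+2}(\Wh)$ have odd order and satisfy $\bar x=x$. Lemma \ref{lem:dual}, with $d=2n+1$, shows that $\sigma^{n+1}x$ satisfies the hypothesis of Proposition \ref{prop:formal}.
\end{proof}

\begin{remark}
The families and contractions above are supported in a Darboux ball, so they can be placed in any contact manifold of dimension $2n+1$. If the ball is disjoint from an overtwisted disk, the families become contractible through contactomorphisms, by the parametric $h$--principle of \cite{BEM}. Their survival on the standard sphere thus depends on its tightness.
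\end{remark}

\section{Higher homotopy groups}\label{sec:higher}

\noindent Propositions \ref{prop:retract} and \ref{prop:formal} hold in all degrees. We can therefore propagate the classes of Theorem \ref{thm:formal} beyond the stable range. Let $p$ be an odd prime. We use the following facts.
\begin{itemize}
\item[1)] The map $A(*)\longrightarrow K(\Z)$ is a $p$--local isomorphism on homotopy groups in degrees below $2p-2$ \cite{Wa}. Hence $\pi_j(\Wh)_{(p)}\cong K_j(\Z)_{(p)}$ for $0<j<2p-3$.
\item[2)] Let $m\geq2$ be even. The groups $K_{2m-2}(\Z)$ and $K_{2m-1}(\Z)$ are finite. Up to powers of $2$, their orders are the numerator and the denominator of $B_m/2m$, where $B_m$ is the Bernoulli number \cite[Chapter VI]{We}. In particular $K_{22}(\Z)=\Z/691$, and $K_{2m-1}(\Z)$ has no $p$--torsion unless $p-1$ divides $m$.
\item[3)] Duality agrees with the Adams operation $\psi^{-1}$, see \cite{FGV}. It acts on $K_{2m-2}(\Z)_{(p)}\cong H^2_{\text{\'et}}(\Z[1/p],\Z_p(m))$ by $(-1)^m$.
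\item[4)] Multiplication by $v_1$ is an isomorphism $K_j(\Z;\Z/p)\longrightarrow K_{j+2p-2}(\Z;\Z/p)$ for $j\geq2$. This is a consequence of the Quillen--Lichtenbaum conjecture, proved by Rost and Voevodsky, see \cite[Chapter VI]{We}.
\item[5)] For $j\geq3$ the Adams map $v_1$ exists as a map of Moore spaces $\S^{j+2p-3}\cup_pe^{j+2p-2}\longrightarrow\S^{j-1}\cup_pe^j$ \cite{CN}. So it acts naturally on the groups $\pi_j(X;\Z/p)$ of any pointed space $X$.
\end{itemize}

\noindent Suppose that $p$ is irregular, so that it divides the numerator of $B_m$ for some even $m\leq p-3$. By 1)--3), the group $\pi_{2m-2}(\Wh)$ contains an element of order $p$ fixed by duality. Theorems \ref{thm:split} and \ref{thm:formal} give a formally trivial element of order $p$ in $\pi_{2m-4}(\Cont(\S^{2n+1},\xi_0))$ for every $n\geq6m-4$.

\begin{proof}[Proof of Corollary \ref{cor:691}]
Let $p=691$, so that $2p-2=1380$. Denote the Bockstein homomorphism by $\mathfrak b$. For $d\geq71$, Theorem \ref{thm:stable} and facts 1) and 2) give $\pi_{20}(P(d))_{(p)}\cong\Z/p$ and $\pi_{21}(P(d))_{(p)}=0$. Hence
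$$\mathfrak b:\pi_{21}(P(d);\Z/p)\longrightarrow\pi_{20}(P(d))_{(p)}$$
is an isomorphism. Let $x$ generate $\pi_{21}(P(n);\Z/p)$. By 3) and Lemma \ref{lem:dual}, there is a class $z\in\pi_{21}(P(2n+2);\Z/p)$ with $\sigma^{n+1}x=\kappa\partial z$. Using 5), define
$$x_j=\mathfrak b(x\circ v_1^j)\in\pi_{20+1380j}(P(n)).$$
Then $p\,x_j=0$ and $\sigma^{n+1}x_j=\kappa\partial\,\mathfrak b(z\circ v_1^j)$. By Proposition \ref{prop:formal}, the class $L_*x_j$ is formally trivial.\\

\noindent It remains to see that it is non--zero. Consider the composition
$$P(n)\stackrel{\st}{\longrightarrow}\SP\simeq\Omega^{\infty+2}\Wh\longrightarrow\Omega^{\infty+2}A(*)\longrightarrow\Omega^{\infty+2}K(\Z).$$
It sends $x$ to a non--zero element of $K_{23}(\Z;\Z/p)$. By 4), it sends $x\circ v_1^j$ to a non--zero element of $K_{23+1380j}(\Z;\Z/p)$. Since $690$ does not divide $m=12+690j$, the finite group $K_{23+1380j}(\Z)$ has order prime to $p$. So the Bockstein is injective in this degree, and $\st_*x_j\neq0$. Proposition \ref{prop:retract} gives $L_*x_j\neq0$. By Lemma \ref{lem:frames} this class remains non--zero in $\pi_{20+1380j}(\Cont(\S^{2n+1},\xi_0))$.
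\end{proof}

\end{document}
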